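\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\PP}{\mathbf P}
\newcommand{\Om}{\Omega}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
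\DeclareMathOperator{\mon}{mon}

\title[Deligne Chern classes of logarithmic connections]{Deligne Chern classes of logarithmic connections and Chern--Simons equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a residue formula, in rational Deligne cohomology, for the Chern character of a flat logarithmic connection with arbitrary residues on a smooth projective variety. In degrees at least two, the Chern character is expressed through the ranks and determinants of the eigenbundles of the residues, and the parabolic Chern character whose weights are the exponents vanishes. This extends Bloch's conjecture, proved by Reznikov when there are no poles and by Iyer and Simpson when the exponents are rational, to all logarithmic connections. The proof deforms a connection to one with rational exponents, along paths whose Chern--Simons forms become exact modulo the Hodge filtration after an explicit correction.
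\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Chern classes of an algebraic vector bundle in Deligne cohomology record both its topological Chern classes and their Abel--Jacobi invariants. The first of them is the determinant line bundle itself, which moves in continuous families even when the bundle is flat. Motivated by a question of Cheeger and Simons \cite{CS}, Bloch \cite{Bl} conjectured that all the higher classes of a flat bundle on a smooth projective variety are torsion. Reznikov proved this in \cite{Re}.

Most flat bundles that occur in geometry have singularities. They extend to bundles $E$ on a smooth projective variety $X$, with a connection having logarithmic poles along a simple normal crossing divisor $D=D_1+\dots+D_s$. Ohtsuki \cite{Oh} and Esnault and Viehweg \cite[Appendix B]{EV1} computed the Chern character of $E$ in complex cohomology from the residues $R_i$ of the connection. In multi-index notation their formula is
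\begin{equation}\label{eq:EV}
\ch_p(E)=(-1)^p\sum_{|\mu|=p}\frac{1}{\mu!}\Tr(R^\mu)\cdot D^\mu \quad\in H^{2p}(X,\C).
\end{equation}
For $D=\emptyset$, Bloch's conjecture says that this formula remains true in rational Deligne cohomology when $p\geq 2$. The logarithmic form of his problem is to find and prove the counterpart of \eqref{eq:EV} in Deligne cohomology.

Iyer and Simpson have studied this problem when the \emph{exponents}, that is, the eigenvalues of the residues, are rational. In \cite{IS1} and \cite{IS2} they formulated it in terms of parabolic Chern characters, and treated local monodromy of finite order. For nilpotent residues they showed that the Chern classes of degree at least two are torsion when $D$ is smooth \cite{IS3}, when $D$ has two components \cite{IS4}, and recently for every $D$ \cite{IS5}. The last paper also treats quasi-unipotent local monodromy. To our knowledge the case of irrational exponents has remained open. Such exponents cannot be removed by a finite cover, and the right hand side of \eqref{eq:EV} has no meaning in Deligne cohomology, which is not a complex vector space. We settle this case, using the theorem for nilpotent residues as an input.

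The method has a parallel in work of Tradler, Wilson and Zeinalian \cite{TWZ}. They describe differential $K$-theory by classifying maps alone, two maps being identified when some homotopy between them has exact Chern--Simons form. When a natural construction does not respect this relation, they compute the defect as an explicit transgression form and use it to correct the construction. Here the homotopies are deformations of the monodromy. Their Chern--Simons forms are not exact, and the correction is a virtual twist of the bundle along $D$.

In section 2 we recall the homotopy formula for Deligne Chern classes, and adapt the notion of $CS$-equivalence to holomorphic families. We also state the theorem of Iyer and Simpson, and a theorem of Esnault and Kerz \cite{EK} by which every representation can be deformed to one with quasi-unipotent local monodromy.

In section 3 we define a weighted Chern character, which interpolates the Chern characters of the different extensions of a local system to $X$. We compute its Chern--Simons form in a family. The result involves only the exponents and the variation of the determinants of the eigenbundles of the residues.

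In section 4 we show that this Chern--Simons form is exact modulo the Hodge filtration, provided the weights satisfy the rational affine relations that hold among the exponents throughout the family. The main step is to show that the exponents can be moved while all the determinants stay fixed. It compares the algebraic structure on representations with that on connections, an idea which goes back to Simpson's work in rank one \cite{Si}; see \cite{BLW} for a related use in higher rank.

To describe the outcome, choose a $\Q$-linear map $\varphi:\C\to\Q$ with $\varphi(1)=1$. For a multi-index $\mu$, let $E_{\mu,\alpha}$ be the joint generalized eigenbundles of the residues on the intersection of those $D_i$ with $\mu_i>0$. Theorem \ref{thm:main} states that, for every $p\geq 2$ and every such $\varphi$,
\begin{multline*}
(-1)^{p-1}\ch_p(E)=\sum_{|\mu|=p-1}\sum_\alpha\frac{\varphi(\alpha)^\mu}{\mu!}\,c_1(E_{\mu,\alpha})\cdot D^\mu\\
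+(p-1)\sum_{|\mu|=p}\sum_\alpha\frac{\varphi(\alpha)^\mu}{\mu!}\,\rk(E_{\mu,\alpha})\cdot D^\mu
\end{multline*}
in $H^{2p}_{\mathcal D}(X,\Q(p))$. The first Chern classes cannot be eliminated from this formula, see Example \ref{ex:product}.

For rational exponents the choice of $\varphi$ plays no role. For irrational exponents, the independence of $\varphi$ gives relations among the strata of $D$ in the intermediate Jacobians of $X$. For instance, if $D$ is smooth and connected and its self-intersection is not torsion in Deligne cohomology, then every local system on $X\setminus D$ has quasi-unipotent monodromy around $D$ (Corollary \ref{cor:relations}).

\section{Deligne Cohomology and Chern--Simons Forms}

This section collects the definitions and the known results that we use. Throughout, $X$ is a smooth connected complex projective variety, and we identify holomorphic and algebraic coherent sheaves on $X$. We write
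\[
\HH^p(X)=H^{2p}_{\mathcal D}(X,\Q(p)),
\]
and suppress Tate twists. The cycle map $CH^*(X)_\Q\to\HH^*(X)$ is a ring homomorphism which commutes with pullback and proper pushforward. If $F$ denotes the Hodge filtration, there is a natural $\Q$-linear map
\[
J:H^{2p-1}(X,\C)/F^p\to\HH^p(X).
\]
Its kernel is the image of $H^{2p-1}(X,\Q)$, and so is \emph{countable}. See \cite{EV2} for this material. We regard the Dolbeault group $H^{p-1,p}(X)=F^{p-1}/F^p$ as a subspace of the source of $J$.

By a \emph{family} we mean a holomorphic vector bundle $E$ on $X\times B$, where $B$ is a polydisc, with fibers $E_t$ for $t\in B$. Choose a smooth connection on $E$ whose $(0,1)$-part is $\bar\partial$, and let $\Phi$ be its curvature multiplied by $\ii/2\pi$. The Chern--Simons form of a path $\gamma$ in $B$ is the fiber integral
\[
CS_p(\gamma)=\int_\gamma\frac{1}{p!}\Tr(\Phi^p),
\]
which is a form of degree $2p-1$ on $X$. The component $\Phi^{1,1}$ represents the Atiyah class of $E$. Its restriction to $X\times\{t\}$ gives the class $\at(E_t)\in H^1(X,\Om^1\otimes\End E_t)$. Its contraction with a holomorphic tangent vector $v\in T_tB$ gives a class $\kappa_E(v)\in H^1(X,\End E_t)$, which is a fixed nonzero multiple of the Kodaira--Spencer class.

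These classes do not depend on the connection, so they are compatible with direct sums and with restriction to submanifolds of $X$. We identify the Lie algebra of $\Pic(X)$ with $H^1(X,\OO)$ in such a way that $\Tr\kappa_E$ is the differential of the map $t\mapsto\det E_t$.

\begin{defn}
The \emph{Chern--Simons one-form} of the family $E$ is the smooth $(1,0)$-form on $B$, with values in $H^{p-1,p}(X)$, given by
\[
\Theta^E_p(v)=\frac{1}{(p-1)!}\Tr\big(\kappa_E(v)\,\at(E_t)^{p-1}\big).
\]
\end{defn}

The next lemma is the homotopy formula of differential cohomology, read in Deligne cohomology. Its infinitesimal version goes back to Griffiths \cite{Gr}.

\begin{lem}\label{lem:homotopy}
For any path $\gamma$ in $B$, the class of $CS_p(\gamma)$ in $H^{2p-1}(X,\C)/F^p$ is $\int_\gamma\Theta_p^E$, and
\[
\ch_p(E_{\gamma(1)})-\ch_p(E_{\gamma(0)})=J\Big(\int_\gamma\Theta^E_p\Big)\quad\in\HH^p(X).
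\]
The form $\Theta_p^E$ is closed.
\end{lem}

\begin{proof}
The space $H^{2p-1}(X,\C)/F^p$ is computed by the complex of smooth forms modulo $F^p$. Since $\Phi$ has no $(0,2)$-part, $CS_p(\gamma)$ lies in $F^{p-1}$, and its component of type $(p-1,p)$ is the integral along $\gamma$ of the forms representing $\Theta^E_p$. This proves the first statement.

By \cite[Proposition 2.9]{CS}, the Cheeger--Simons characters $\widehat{\ch}_p$ of the connections at the two ends of $\gamma$ differ by the form $CS_p(\gamma)$. Characters with curvature in $F^p$ map multiplicatively to Deligne cohomology. This map sends the Cheeger--Simons classes of a connection with $(0,1)$-part $\bar\partial$ to the Deligne Chern classes, see \cite[Theorem 2]{DHZ} and \cite{Br}. It sends a form $\eta$ with $d\eta\in F^p$ to $J[\eta]$, which fixes the sign of $J$. The formula follows.

In particular, the integral of $\Theta_p^E$ over a loop lies in the countable group $\ker J$. It varies continuously as the loop is contracted, so it is zero.
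\end{proof}

We make the following variant of the equivalence relation in \cite[Section 3]{TWZ}.

\begin{defn}\label{defn:CSequiv}
A \emph{virtual family} is a formal $\Q$-linear combination of families over the same polydisc. We extend $\ch_p$ and $\Theta_p$ linearly. A virtual family is \emph{$CS$-trivial} if $\Theta_p=0$ for all $p\geq 2$, that is, if the forms $CS_p(\gamma)$ with $p\geq 2$ are exact modulo $F^p$ for every path $\gamma$. Two virtual bundles are \emph{$CS$-equivalent} if they are joined by a finite chain of $CS$-trivial virtual families.
\end{defn}

\begin{cor}\label{cor:CSequiv}
$CS$-equivalent virtual bundles have the same class $\ch_p\in\HH^p(X)$ for every $p\geq 2$.
\end{cor}

\subsection{Logarithmic connections}

Let $D=D_1+\dots+D_s$ be a simple normal crossing divisor, with smooth connected components $D_i$, and let $U=X\setminus D$. For $I\subset\{1,\dots,s\}$ let $\iota_I:D_I\to X$ be the inclusion of $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=X$. We write $x_i=c_1(\OO(D_i))$.

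\begin{defn}
A \emph{logarithmic connection} is a vector bundle $E$ on $X$ with an integrable connection $\nabla:E\to\Om^1_X(\log D)\otimes E$. Its residues $R_i\in\End(E|_{D_i})$ have constant eigenvalues, called the \emph{exponents}, and they commute on intersections. For $\alpha\in\C^I$ we denote by $E_{I,\alpha}$ the joint generalized eigenbundle of the $R_i$, $i\in I$, so that
\[
E|_{D_I}=\bigoplus_\alpha E_{I,\alpha}.
\]
The connection is \emph{non-resonant} if no two exponents along the same $D_i$ differ by a nonzero integer.
\end{defn}

Fix a base point of $U$ and loops $\delta_i$ around the $D_i$. Let $\Rep=\Hom(\pi_1(U),GL_r(\C))$, regarded as a reduced affine variety. We will need Deligne's extension with parameters.

\begin{defn}\label{defn:Deligne}
Let $\rho_t\in\Rep$ depend holomorphically on $t\in B$. For each $i$, let $\ell_i$ be a holomorphic function with $\exp(-2\pi\ii\,\ell_i(z))=z$, defined on an open set which contains the eigenvalues of all the $\rho_t(\delta_i)$. On a coordinate polydisc $W\subset X$ in which $D$ is given by $\prod_{i\in I}z_i=0$, the local monodromies $M_i(t)$ commute. Put $R_i(t)=\ell_i(M_i(t))$. Applying $\prod z_i^{R_i(t)}$ to a multivalued flat frame gives a single-valued frame, in which
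\begin{equation}\label{eq:normal}
\nabla=d+\sum_{i\in I}R_i(t)\frac{dz_i}{z_i}.
\end{equation}
These frames define a family $E$ on $X\times B$, called the \emph{Deligne extension} of $\rho_t$ given by the $\ell_i$. Its fibers are non-resonant logarithmic connections.
\end{defn}

We recall three facts from \cite[Chapter II]{De}. The eigenvalues of the monodromy of a logarithmic connection around $D_i$ are the numbers $\exp(-2\pi\ii\,\alpha)$, for $\alpha$ an exponent along $D_i$. A non-resonant logarithmic connection is the Deligne extension of its monodromy with the given exponents. Finally, a horizontal isomorphism over $U$ between two logarithmic connections is meromorphic along $D$.

The two deeper results that we rely on are the following. The first is the main theorem of the preprint \cite{IS5}. The extended Chern--Simons classes considered there lift the Deligne Chern classes, by the argument of \cite{DHZ} as explained in \cite[Section 5]{IS3}, and we use only this consequence.

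\begin{thm}[Iyer and Simpson \cite{IS5}]\label{thm:IS}
Let $E$ be a logarithmic connection on $(X,D)$ with nilpotent residues, that is, the canonical extension of a local system with unipotent local monodromy. For $p\geq 2$ its extended Chern--Simons class in $H^{2p-1}(X,\C/\Z)$ is torsion. In particular, $\ch_p(E)=0$ in $\HH^p(X)$ for $p\geq 2$.
\end{thm}

Here one may pass between $c_p$ and $\ch_p$ because $c_1(E)$ lies in the image of $J$, which is an ideal of square zero.

\begin{thm}[Esnault and Kerz {\cite[Theorem 1.3]{EK}}]\label{thm:EK}
The representations $\rho$ for which all eigenvalues of all the $\rho(\delta_i)$ are roots of unity are Zariski dense in $\Rep$.
\end{thm}

\section{An Explicit Weighted Chern Character}

In this section we construct the correction of the Chern character that is used in the proof, and we compute its Chern--Simons one-form. For rational weights it is a parabolic Chern character in the sense of \cite{IS1} and \cite{IS2}. We regard it as a polynomial in the weights, which we keep independent of the exponents.

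\subsection{Weights and change of extension}

For a multi-index $\mu=(\mu_1,\dots,\mu_s)$ with support $I=\{i:\mu_i>0\}$, we write $E_{\mu,\alpha}=E_{I,\alpha}$. For a class $y$ on $D_I$ we write
\[
y\cdot D^\mu=\iota_{I*}(y)\prod_{i\in I}x_i^{\mu_i-1}.
\]

\begin{defn}\label{defn:weighted}
Let $A$ be a commutative $\Q$-algebra. A \emph{weight} is a collection $a=(a_1,\dots,a_s)$ of functions $a_i:\C\to A$. For $\alpha\in\C^I$ put $a(\alpha)^\mu=\prod_{i\in I}a_i(\alpha_i)^{\mu_i}$. The \emph{weighted Chern character} of a logarithmic connection $E$ is
\[
\ch^a(E)=\sum_\mu\sum_\alpha\frac{a(\alpha)^\mu}{\mu!}\,\ch(E_{\mu,\alpha})\cdot D^\mu\quad\in CH^*(X)\otimes A.
\]
Its component $\ch_p^a(E)$ of codimension $p$ is a polynomial of degree at most $p$ in the values of the $a_i$ at the exponents. We use the same notation for its image in $\HH^p(X)\otimes A$. A \emph{linear weight} is one for which all the $a_i$ are equal to a single $\Q$-linear map $\varphi:\C\to A$ with $\varphi(1)=1$.
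\end{defn}

For a line bundle with exponents $\alpha_i$ this class is $\exp(c_1(E)+\sum a_i(\alpha_i)x_i)$. The definition also makes sense if the smooth divisors $D_i$ are disconnected, and the class does not change when they are split into their components. We allow this in the present subsection.

\begin{lem}\label{lem:lattice}
Suppose that $a_i(z+1)=a_i(z)+1$ for all $i$ and $z$. Then $\ch^a(E)$ depends only on the monodromy of $E$.
\end{lem}

\begin{proof}
Put
\[
w(b,x)=\frac{e^{bx}-1}{1-e^{-x}}\in\Q[b][[x]],\quad\text{so that}\quad 1+w(b,x)-e^{-x}w(b+1,x)=0.
\]
For a bundle $G$ on $D_I$, Riemann--Roch gives $\ch(\iota_{I*}G)=\iota_{I*}(\ch G)\prod_{i\in I}(1-e^{-x_i})/x_i$. Summing over the multi-indices with a given support, we obtain
\begin{equation}\label{eq:wform}
\ch^a(E)=\sum_I\sum_{\alpha\in\C^I}\ch(\iota_{I*}E_{I,\alpha})\prod_{i\in I}w(a_i(\alpha_i),x_i).
\end{equation}

We extend this expression to the abelian category of coherent sheaves $\EE$ with an integrable logarithmic connection. If $\EE$ is annihilated by the ideal of $D_i$, then $R_i=\nabla_{z_i\partial/\partial z_i}$ is independent of coordinates, $\OO$-linear and horizontal. So $\EE$ is the direct sum of its generalized eigensheaves in this category. The subsheaf $\OO(-D_i)\subset\OO$ is stable under $d$, with exponent $1$ along $D_i$ and exponent $0$ along the other components. For any $\EE$ we can therefore form the Koszul complex
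\[
K_I(\EE)=\EE\otimes\bigotimes_{i\in I}\big[\OO(-D_i)\to\OO\big].
\]
Its homology sheaves are annihilated by the ideals of the $D_i$, $i\in I$. Define $\ch^a(\EE)$ by \eqref{eq:wform}, with $\iota_{I*}E_{I,\alpha}$ replaced by the alternating sum of the generalized $\alpha$-eigensheaves of these homology sheaves. This agrees with the previous definition when $\EE$ is locally free, and it is additive in short exact sequences.

We claim that $\ch^a(\EE)=0$ if $\EE$ is supported on $D$. Filtering by products of the ideals of the $D_i$ and passing to eigensheaves, we may assume that $\EE$ is annihilated by the ideal of some $D_j$, and that $R_j$ has a single eigenvalue $\beta$. Then $\EE(-D_j)\to\EE$ is zero, so for $j\notin I$ we have
\[
K_{I\cup\{j\}}(\EE)=K_I(\EE)\oplus K_I(\EE)(-D_j)[1].
\]
The residue $R_j$ has eigenvalue $\beta$ on the first summand and $\beta+1$ on the second, and the twist does not change the other residues. Hence the terms of \eqref{eq:wform} indexed by $I$ and $I\cup\{j\}$ add up to the term indexed by $I$, multiplied by
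\[
1+w(a_j(\beta),x_j)-e^{-x_j}w(a_j(\beta)+1,x_j)=0.
\]
This proves the claim.

If $E$ and $E'$ have the same monodromy, then $E(-nD)$ embeds horizontally in both for large $n$, with quotients supported on $D$. So $\ch^a(E)=\ch^a(E(-nD))=\ch^a(E')$.
\end{proof}

Suppose now that $E$ is non-resonant. We label its distinct exponents along $D_i$ as $\alpha_{i,k}$, with $(i,k)$ in a finite set $K$, and regard them as a vector $\alpha\in\C^K$. Only the vector $a=(a_i(\alpha_{i,k}))\in A^K$ matters in $\ch^a(E)$. For $n\in\Z^K$, let $E(n)$ be the Deligne extension of the same local system with exponents $\alpha-n$.

\begin{cor}\label{cor:interpolate}
If $E$ is non-resonant and $n\in\Z^K$, then $\ch^n(E)=\ch(E(n))$.
\end{cor}

\begin{proof}
By non-resonance there is a weight $a$ as in Lemma \ref{lem:lattice} with $a_i(\alpha_{i,k})=n_{i,k}$. It vanishes at all the exponents of $E(n)$, so $\ch^a(E)=\ch^a(E(n))=\ch(E(n))$.
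\end{proof}

The case of rational exponents is due to Iyer and Simpson. We deduce it from Theorem \ref{thm:IS} in the form that we need.

\begin{lem}\label{lem:rational}
If all exponents of $E$ are rational and $\varphi$ is a linear weight, then $\ch_p^\varphi(E)=0$ in $\HH^p(X)\otimes A$ for $p\geq 2$.
\end{lem}

\begin{proof}
Let $m$ be a common denominator of the exponents. By Kawamata's covering lemma \cite[Proposition 4.1.12]{La}, there is a finite flat map $f:Y\to X$ from a smooth projective variety such that $f^*D_i=mD_i'$, where the $D_i'$ are smooth and their sum has simple normal crossings. The connection $f^*E$ has residues $mR_i$, and $(f^*E)_{I,m\alpha}$ is the pullback of $E_{I,\alpha}$ to $D'_I$. Since $f^*x_i=mx_i'$ and the cycle of $f^{-1}(D_I)$ is $m^{|I|}D'_I$, Definition \ref{defn:weighted} gives
\[
f^*\ch^\varphi(E)=\ch^\varphi(f^*E).
\]
The local monodromy of $f^*E$ is unipotent. If $\overline E$ is its canonical extension, then $\ch^\varphi(f^*E)=\ch^\varphi(\overline E)=\ch(\overline E)$ by Lemma \ref{lem:lattice}. The result follows from Theorem \ref{thm:IS}, because $f_*f^*$ is multiplication by the degree of $f$.
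\end{proof}

\subsection{The Chern--Simons form of a family of extensions}

\begin{defn}\label{defn:separated}
A family $E$ of Deligne extensions is \emph{separated} if its exponents along each $D_i$ are given by holomorphic functions $\alpha_{i,k}(t)$ whose values are pairwise distinct for every $t$. For $k=(k_i)_{i\in I}$, the corresponding eigenbundles then form a direct summand $E_{I,k}$ of $E|_{D_I\times B}$. Let $\PP=\prod_{I,k}\Pic(D_I)$, and consider the holomorphic maps
\[
\alpha:B\to\C^K,\qquad P:B\to\PP,\quad P(t)=P(E_t)=\big(\det (E_t)_{I,k}\big)_{I,k}.
\]
The differential $dP$ is a closed one-form with values in the Lie algebra $\bigoplus_{I,k}H^1(D_I,\OO)$ of $\PP$.
\end{defn}

\begin{lem}\label{lem:shift}
For $n\in\Z^K$, the difference $P(E_t(n))-P(E_t)\in\PP$ depends only on $n$ and on the ranks of the eigenbundles over the components of the strata. In particular it is independent of $t$.
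\end{lem}

\begin{proof}
In the frame \eqref{eq:normal}, the bundle $E_t$ is the direct sum of the joint generalized eigenspaces of the local monodromies. The bundle $E_t(n)$ is obtained by twisting the summand with labels $(k_j)$ by $\OO(\sum_j n_{j,k_j}D_j)$. So, away from the $D_j$ with $j\notin I$, there is a canonical isomorphism
\[
(E_t)_{I,k}\otimes\OO\Big(\sum_{i\in I}n_{i,k_i}D_i\Big)\to E_t(n)_{I,k}.
\]
Along each component of $D_{I\cup\{j\}}$, its determinant has order $\sum_l n_{j,l}\rk E_{I\cup\{j\},(k,l)}$.
\end{proof}

For $\lambda\in\C^K$ and $\xi=(\xi_{I,k})$ in the Lie algebra of $\PP$, define
\[
\BB_p(\lambda;\xi)=\sum_{|\mu|=p-1}\sum_k\frac{1}{\mu!}\Big(\prod_{i\in I}\lambda_{i,k_i}^{\mu_i}\Big)\,\xi_{I,k}\cdot D^\mu\quad\in H^{p-1,p}(X),
\]
where $I$ is the support of $\mu$. This expression is linear in $\xi$, and homogeneous of degree $p-1$ in $\lambda$.

\begin{prop}\label{prop:CSform}
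For a separated family, $\Theta_p^E=\BB_p(-\alpha;dP)$.
\end{prop}

\begin{proof}
Fix $t$. We first represent the Atiyah class by a patched connection, as suggested by Deligne, compare \cite{IS3}. Near a point of $D_i$, the matrix $R_i(t)$ in \eqref{eq:normal} is the function $\ell_i$ of the local monodromy around $D_i$, so it defines an endomorphism which does not depend on the chart. Thus the residue extends to a holomorphic horizontal endomorphism $R_i$ of $E_t$ over a neighborhood $T_i$ of $D_i$. After shrinking the neighborhoods, $R_i$ and $R_j$ commute on $T_i\cap T_j$.

Choose a Hermitian metric on $\OO(D_i)$ for which the canonical section $\sigma_i$ has norm one outside a compact subset of $T_i$, and put $\beta_i=\partial\log|\sigma_i|^2$. This form is supported in $T_i$, and near $D_i$ it differs from $dz_i/z_i$ by a smooth $(1,0)$-form. The form $\theta_i=\frac{\ii}{2\pi}d\beta_i$ extends smoothly to $X$ as the Chern form of $\OO(D_i)$. By \eqref{eq:normal},
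\[
\bar\partial+\nabla-\sum_iR_i\beta_i
\]
is a smooth connection on $E_t$. Since the $R_i$ are horizontal and commute, its curvature is $-\sum R_i\,d\beta_i$. So $\at(E_t)$ is represented by $-\sum R_i\theta_i$. If $\kappa$ is a form representing $\kappa_E(v)$, then
\begin{equation}\label{eq:expand}
\Theta_p^E(v)=(-1)^{p-1}\sum_{|\mu|=p-1}\frac{1}{\mu!}\big[\Tr(\kappa R^\mu)\,\theta^\mu\big].
\end{equation}

Let $I$ be the support of $\mu$. The form $\eta=\Tr(\kappa R^\mu)$ is $\bar\partial$-closed on $\bigcap_{i\in I}T_i$. For $i\in I$, write $\theta^\mu=\theta^{\mu'}\theta_i$. Then $\eta\,\theta^{\mu'}$ extends by zero to a smooth $\bar\partial$-closed form on $T_i$. By the Poincar\'e--Lelong formula, $\theta_i$ differs from the current of integration on $D_i$ by $\frac{\ii}{2\pi}\bar\partial$ of the current $\beta_i$, which has compact support in $T_i$. So $[\eta\,\theta^\mu]$ is the Gysin image of the class of $\eta\,\theta^{\mu'}|_{D_i}$. Repeating this on $D_i$ for the remaining indices, we find
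\begin{equation}\label{eq:gysin}
\big[\Tr(\kappa R^\mu)\,\theta^\mu\big]=\big[\eta|_{D_I}\big]\cdot D^\mu=\sum_k\Tr\big(\kappa_{E_{I,k}}(v)R^\mu\big)\cdot D^\mu.
\end{equation}

On the family $E_{I,k}$ we have $R^\mu=\prod_{i\in I}\alpha_{i,k_i}^{\mu_i}+N$, where $N$ is a nilpotent holomorphic endomorphism. In each of finitely many charts \eqref{eq:normal}, $N$ depends on $t$ alone. So, over a dense open subset of $B$, the kernels of the powers of $N$ are subbundles. There we may compute $\kappa_{E_{I,k}}$ with a connection that preserves these subbundles, and since $N$ lowers the filtration, $\Tr(\kappa_{E_{I,k}}(v)N)=0$. Therefore
\[
\Tr\big(\kappa_{E_{I,k}}(v)R^\mu\big)=\Big(\prod_{i\in I}\alpha_{i,k_i}^{\mu_i}\Big)\,dP_{I,k}(v).
\]
With \eqref{eq:expand} and \eqref{eq:gysin} this proves the formula on a dense subset of $B$, and both sides are continuous.
\end{proof}

\begin{ex}\label{ex:product}
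The form $\Theta_p^E$ need not vanish for $p\geq2$. Let $C$ be a curve of positive genus, $X=\mathbb P^1\times C$ and $D=\{0,\infty\}\times C$. For any $\alpha\in\C$, the bundle $\OO_{\mathbb P^1}(1)$ has a logarithmic connection with exponents $\alpha$ and $-1-\alpha$. Let $E$ be its exterior product with a flat line bundle $L$ on $C$. Then $\ch_2(E)=x_1\,c_1(L)$, which is the point $L$ in the Albanese variety $\Pic^0(C)$ of $X$. It moves with $L$, although the residues are fixed.
\end{ex}

\begin{defn}\label{defn:virtual}
Let $a\in\Q^K$. By Lagrange interpolation, we can choose finitely many $n\in\Z^K$ and $c_n\in\Q$ such that $Q(a)=\sum c_nQ(n)$ for every polynomial $Q$ of degree at most $\dim X$. For a separated family $E$, the \emph{twist} of $E$ by $a$ is the virtual family
\[
E(a)=\sum_n c_n\,E(n).
\]
\end{defn}

\begin{cor}\label{cor:twist}
For $a\in\Q^K$ we have $\ch(E_t(a))=\ch^a(E_t)$ and
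\[
\Theta_p^{E(a)}=\BB_p(a-\alpha;dP).
\]
In particular, the right hand side is a closed one-form on $B$.
\end{cor}

\begin{proof}
The first formula follows from Corollary \ref{cor:interpolate}. For $n\in\Z^K$, the family $E(n)$ is separated with exponents $\alpha-n$, and it has the same form $dP$ as $E$ by Lemma \ref{lem:shift}. So $\Theta_p^{E(n)}=\BB_p(n-\alpha;dP)$ by Proposition \ref{prop:CSform}. This is a polynomial in $n$ of degree at most $p-1$, and it is zero if $p>\dim X$. The second formula follows, and closedness is part of Lemma \ref{lem:homotopy}.
\end{proof}

\section{Constructing $CS$-Equivalences}

We now prove that $\ch_p^\varphi(E)$ vanishes for $p\geq 2$ without any assumption on the exponents, and deduce the residue formula. We first explain where the difficulty lies.

By Theorem \ref{thm:EK}, the monodromy of $E$ can be deformed to one with rational exponents, to which Lemma \ref{lem:rational} applies. If the weight could follow the exponents along the way, so that $a=\alpha(t)$, then the form in Corollary \ref{cor:twist} would vanish for $p\geq 2$. But the twist $E(a)$ exists only for rational $a$, so the weight has to stay fixed while the exponents move. This leaves the error $\BB_p(a-\alpha;dP)$.

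The error is a closed form, and this ties the variation of the exponents to the variation of the determinants. The relation is of the same kind as the symmetry of Neumann and Zagier \cite{NZ} for the cusps of a hyperbolic $3$-manifold. We will show that the exponents can be varied independently of the determinants. Closedness then forces the error to vanish.

\subsection{Rational to Generic}\label{sec:generic}

Fix an irreducible component of $\Rep$. Let $S_0$ be the set of its smooth points that lie on no other component, and at which each $\rho(\delta_i)$ has the largest number of distinct eigenvalues that occurs on the component. This is a nonempty Zariski open subset of $\Rep$. There is a connected finite \'etale cover $S\to S_0$ on which the distinct eigenvalues of the $\rho(\delta_i)$ are invertible regular functions $\chi_{i,k}$, with $(i,k)\in K$.

On the universal cover $\widetilde S$, choose any holomorphic functions $\alpha_{i,k}$ with $\exp(-2\pi\ii\,\alpha_{i,k})=\chi_{i,k}$. For $t\in\widetilde S$ let $E_t$ be the Deligne extension with exponents $\alpha(t)$. These bundles form a separated family over every sufficiently small polydisc in $\widetilde S$, so we have a holomorphic map
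\[
\Psi=(\alpha,P):\widetilde S\to\C^K\times\PP.
\]
Its image lies in one connected component of the target, which is an algebraic variety. Let $Z$ be the Zariski closure of the image. It is irreducible, since $\widetilde S$ is a connected manifold.

For $g\in\pi_1(S)$ we have $\alpha(gt)=\alpha(t)+n(g)$, where $n:\pi_1(S)\to\Z^K$ is a homomorphism. Let $\Lambda$ be its image, and let $\Lambda_\C\subset\C^K$ be the span of $\Lambda$. By Theorem \ref{thm:EK} there is a point $t_0\in\widetilde S$ with $\alpha(t_0)\in\Q^K$. So the affine subspace
\[
\Aff=\alpha(t_0)+\Lambda_\C
\]
is defined over $\Q$.

\begin{lem}\label{lem:affine}
The map $\alpha$ takes values in $\Aff$.
\end{lem}

\begin{proof}
Let $m\in\Z^K$ be orthogonal to $\Lambda$. Then $m\cdot\alpha$ descends to $S$, so the invertible regular function $\chi^m$ has a single-valued logarithm on $S$. It therefore has neither zeros nor poles along the boundary divisors of a smooth compactification of $S$, and it is constant. Hence $m\cdot\alpha$ is constant.
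\end{proof}

\begin{lem}\label{lem:translation}
The variety $Z$ is invariant under translation by $\Lambda_\C\times\{0\}$.
\end{lem}

\begin{proof}
The identity component $\PP^0$ of $\PP$ is an abelian variety. Let $H$ be the stabilizer of $Z$ in the algebraic group $\C^K\times\PP^0$. For $g\in\pi_1(S)$ we have $E_{gt}=E_t(-n(g))$, so Lemma \ref{lem:shift} gives
\[
\Psi(gt)=\Psi(t)+(n(g),M_g)
\]
with $M_g$ independent of $t$. Since $\widetilde S$ is connected, $M_g\in\PP^0$. Thus $(n(g),M_g)\in H$.

The image $V$ of $H$ in $\C^K$ is an algebraic subgroup, hence a linear subspace, and it contains $\Lambda$. Let $H'=H\cap\PP^0$. Then $H/H'$ is the graph of an algebraic homomorphism $V\to\PP^0/H'$. Every morphism from an affine space to an abelian variety is constant, so $V\times\{0\}\subset H$.
\end{proof}

The map $\Psi$ is transcendental in the monodromy, but it is algebraic in the connection. This bounds the size of $Z$.

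\begin{lem}\label{lem:rank}
The maximal rank $d$ of the differential of $\Psi$ is equal to $\dim Z$.
\end{lem}

\begin{proof}
Clearly $d\leq\dim Z$. Choose a countable algebraically closed subfield $k_0\subset\C$ over which $X$, the $D_i$ and the base point are defined. Consider the following data over $k_0$:
\begin{enumerate}
\item a smooth irreducible affine variety $N$;
\item a vector bundle of rank $r$ on $X\times N$, with an integrable logarithmic connection relative to $N$ and a frame along the base point;
\item regular functions $\alpha^N_{i,k}$ on $N$, for $(i,k)\in K$, such that $\alpha^N_{i,k}-\alpha^N_{i,l}$ is invertible for $k\neq l$, and the characteristic polynomial of $R_i$ is a product of positive powers of the $T-\alpha^N_{i,k}$.
\end{enumerate}
Up to isomorphism there are countably many such data. Each $E_t$, with its connection, its frame at the base point and its labeled exponents, is defined over a finitely generated $k_0$-subalgebra of $\C$. After inverting one element of this subalgebra, we see that $E_t$ is the fiber of one of these data at a point $y\in N(\C)$.

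For any such data, the eigenbundles are algebraic bundles on $D_I\times N$. So the exponents and the determinants define an algebraic morphism $\Psi^N:N_\C\to\C^K\times\PP$. The monodromy defines a holomorphic map $\mon:N(\C)\to\Rep$.

Let $B\subset\widetilde S$ be a polydisc that maps isomorphically onto an open subset of $\Rep$. Suppose that $t\in B$, and that $E_t$ is the fiber at $y\in N(\C)$. For $y'$ near $y$, the point $t'=\mon(y')$ lies in $B$, and $\exp(-2\pi\ii\,\alpha^N_{i,k}(y'))$ is one of the distinct numbers $\chi_{i,l}(t')$. By continuity $\alpha^N(y')=\alpha(t')$. So the fiber at $y'$ is non-resonant, and it is isomorphic to $E_{t'}$. This shows that $\Psi^N=\Psi\circ\mon$ near $y$. Hence $d\Psi^N$ has rank at most $d$ on a nonempty open subset of the irreducible variety $N_\C$, and the Zariski closure $Z^N$ of the image of $\Psi^N$ has dimension at most $d$.

The polydisc $B$ is covered by countably many closed analytic subsets $\Psi^{-1}(Z^N)$ with $\dim Z^N\leq d$. By Baire's theorem one of them has an interior point, and then it is all of $\widetilde S$. So $Z\subset Z^N$ and $\dim Z\leq d$.
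\end{proof}

\begin{lem}\label{lem:CStrivial}
If $a$ is a rational point of $\Aff$, then the virtual bundles $E_t(a)$, for $t\in\widetilde S$, are all $CS$-equivalent.
\end{lem}

\begin{proof}
By Corollary \ref{cor:twist}, we must show that the closed form $\Theta=\BB_p(a-\alpha;dP)$ vanishes on $\widetilde S$ for $p\geq 2$. It suffices to do this on the dense open set of points $t$ at which $d\Psi$ has maximal rank and $\Psi(t)$ is a smooth point of $Z$. At such a point the image of $d\Psi$ is the tangent space of $Z$, by Lemma \ref{lem:rank}. It contains $\Lambda_\C\times\{0\}$, by Lemma \ref{lem:translation}.

Put $\lambda=a-\alpha(t)$, which lies in $\Lambda_\C$ by Lemma \ref{lem:affine}. We can therefore choose a tangent vector $v$ at $t$ with
\[
d\alpha(v)=\lambda,\qquad dP(v)=0.
\]
Let $\partial_\nu\BB_p$ denote the derivative of $\BB_p$ in its first variable, in the direction $\nu$. Since $\Theta$ and $dP$ are closed, for every tangent vector $w$ at $t$ we have
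\begin{align*}
0=d\Theta(v,w)&=-(\partial_{d\alpha(v)}\BB_p)(\lambda;dP(w))+(\partial_{d\alpha(w)}\BB_p)(\lambda;dP(v))\\
&=-(\partial_\lambda\BB_p)(\lambda;dP(w))=-(p-1)\,\Theta(w),
\end{align*}
where the last step is Euler's identity. Since $p\geq 2$, we conclude that $\Theta(w)=0$.
\end{proof}

\begin{lem}\label{lem:generic}
For $t\in\widetilde S$ and $p\geq 2$, the polynomial $a\mapsto\ch_p^a(E_t)$, with coefficients in $\HH^p(X)$, restricts to the zero polynomial on $\Aff$.
\end{lem}

\begin{proof}
Let $g\in\pi_1(S)$ and $a=\alpha(gt_0)$, which is a rational point of $\Aff$. By Lemma \ref{lem:CStrivial} and Corollaries \ref{cor:CSequiv} and \ref{cor:twist},
\[
\ch_p^a(E_t)=\ch_p^a(E_{gt_0}).
\]
On the right the exponents are rational and equal to the weights, so this class is zero by Lemma \ref{lem:rational}. Thus the polynomial vanishes on $\alpha(t_0)+\Lambda$, which is a translate of a lattice of full rank in the set of rational points of $\Aff$. Since $\HH^p(X)$ is a $\Q$-vector space, the restriction of the polynomial to $\Aff$ is zero.
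\end{proof}

\subsection{Generic to Special}

It remains to treat the representations that do not lie in any $S_0$, such as those at which eigenvalues collide.

\begin{lem}\label{lem:special}
Let $E_0$ be a Deligne extension of any $\rho\in\Rep$, and let $\varphi:\C\to A$ be a linear weight. Then $\ch_p^\varphi(E_0)=0$ in $\HH^p(X)\otimes A$ for $p\geq 2$.
\end{lem}

\begin{proof}
Apply subsection \ref{sec:generic} to a component of $\Rep$ containing $\rho$. There is a holomorphic map $t\mapsto\rho_t$ from a disc $\Delta$ to $\Rep$ with $\rho_0=\rho$, which sends the punctured disc $\Delta^*$ into $S_0$. After replacing $t$ by a power, its restriction to $\Delta^*$ lifts to $S$. The functions $\chi_{i,k}(t)$ are bounded near $0$, so they extend holomorphically to $\Delta$.

We may assume that the functions $\ell_i$ defining $E_0$ are given on disjoint small discs around the eigenvalues of $\rho(\delta_i)$. After shrinking $\Delta$ they define a family $E$ over $\Delta$, with exponents $\alpha_{i,k}(t)=\ell_i(\chi_{i,k}(t))$. The choice of logarithms on $\widetilde S$ was arbitrary, so Lemma \ref{lem:generic} applies to $E_t$ for each $t\neq 0$, with $\Aff=\alpha(t)+\Lambda_\C$. By Lemma \ref{lem:affine} this subspace does not depend on $t\in\Delta^*$, and by continuity it contains $\alpha(0)$.

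Let $K_0$ label the distinct exponents of $E_0$, and let $q:K\to K_0$ send $(i,k)$ to the label of $\alpha_{i,k}(0)$. The affine subspace
\[
\Aff_0=\{b\in\C^{K_0}:b\circ q\in\Aff\}
\]
is defined over $\Q$, and it contains the vector of exponents of $E_0$.

For $b\in\Z^{K_0}$, subtracting the entries of $b$ from the $\ell_i$ on the corresponding discs gives a family over $\Delta$. Its fibers are $E_0(b)$ at $0$, and $E_t(b\circ q)$ at $t\neq 0$. Interpolating as in Definition \ref{defn:virtual}, we get a virtual family for each $b\in\Q^{K_0}$. By Lemma \ref{lem:homotopy} and Corollary \ref{cor:interpolate}, there is a continuous map $h:\Delta\to H^{p-1,p}(X)$ with $h(0)=0$ and
\[
\ch_p^{b\circ q}(E_t)-\ch_p^b(E_0)=J(h(t))\quad\text{for }t\neq 0.
\]
If $b$ is a rational point of $\Aff_0$, the first term vanishes by Lemma \ref{lem:generic}. Then $h(\Delta^*)$ is a connected subset of a coset of the countable group $\ker J$. So $h$ is constant, hence zero, and $\ch_p^b(E_0)=0$.

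It follows that the polynomial $\ch^b_p(E_0)$ restricts to zero on $\Aff_0$, so it vanishes at all $A$-valued points of $\Aff_0$. Since $\varphi$ is $\Q$-linear and $\varphi(1)=1$, it preserves affine equations with rational coefficients. It therefore sends the vector of exponents of $E_0$ to such a point.
\end{proof}

A linear weight satisfies the hypothesis of Lemma \ref{lem:lattice}. So Lemma \ref{lem:special} gives the following statement for all logarithmic connections, resonant or not.

\begin{cor}\label{cor:vanishing}
For every logarithmic connection $E$ and every linear weight $\varphi:\C\to A$, we have $\ch_p^\varphi(E)=0$ in $\HH^p(X)\otimes A$ for $p\geq 2$.
\end{cor}

Taking $A=\C$ and $\varphi$ the identity, this says that the parabolic Chern character whose weights are the exponents vanishes in $\HH^p(X)\otimes_\Q\C$. Varying $\varphi$ gives relations which involve only the strata of $D$ and the eigenvalues of the local monodromy.

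\begin{cor}\label{cor:relations}
Let $\psi:\C\to\Q$ be $\Q$-linear with $\psi(1)=0$. For every logarithmic connection $E$ and every $p\geq 2$,
\[
\sum_{|\mu|=p}\sum_\alpha\frac{\psi(\alpha)^\mu}{\mu!}\,\rk(E_{\mu,\alpha})\cdot D^\mu=0\quad\in\HH^p(X).
\]
In particular, if $D$ is smooth and connected and $c_1(\OO(D))^2\neq 0$ in $\HH^2(X)$, then every local system on $X\setminus D$ has quasi-unipotent monodromy around $D$.
\end{cor}

\begin{proof}
Choose a linear weight $\varphi:\C\to\Q$, and apply Corollary \ref{cor:vanishing} to $\varphi+u\psi:\C\to\Q[u]$. The sum above is the coefficient of $u^p$. For the second statement, take a Deligne extension and $p=2$. The relation becomes $\big(\sum_\alpha\psi(\alpha)^2\rk E_{\{1\},\alpha}\big)x_1^2=0$. So $\psi(\alpha)=0$ for every exponent $\alpha$ and every $\psi$, which means that the exponents are rational.
\end{proof}

\subsection{Restriction to the Strata}

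To solve for $\ch_p(E)$ we need the analogue of Corollary \ref{cor:vanishing} for the eigenbundles. Fix a linear weight $\varphi$. For $\alpha\in\C^I$ define a class on $D_I$ by
\begin{equation}\label{eq:stratum}
c_{I,\alpha}=\prod_{i\in I}e^{\varphi(\alpha_i)x_i}\sum_{I'\cap I=\emptyset}\ \sum_{\beta\in\C^{I'}}\iota_*\big(\ch E_{I\cup I',(\alpha,\beta)}\big)\prod_{j\in I'}\frac{e^{\varphi(\beta_j)x_j}-1}{x_j},
\end{equation}
where $\iota:D_{I\cup I'}\to D_I$ is the inclusion. For $I=\emptyset$ this is $\ch^\varphi(E)$.

\begin{lem}\label{lem:strata}
The image of $c_{I,\alpha}$ in $\HH^p(D_I)\otimes A$ is zero for $p\geq 2$.
\end{lem}

\begin{proof}
By Bertini's theorem there are rational functions $f_i$ on $X$, for $i\in I$, with divisors $D_i+H_i-H_i'$, such that the $H_i$ and $H_i'$ are smooth and $D^+=D+\sum_{i\in I}(H_i+H_i')$ has simple normal crossings. Let $D'$ be the divisor cut out on $D_I$ by the $H_i$, the $H'_i$, and the $D_j$ with $j\notin I$. A vector field on $D_I$ which is logarithmic along $D'$ lifts uniquely to a section of $T_X(-\log D^+)|_{D_I}$ annihilated by all the $df_i/f_i$. Letting the lifts act through $\nabla$ defines a connection on $E|_{D_I}$, with logarithmic poles along $D'$.

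Near a point of $D_I$ we can choose coordinates adapted to $D^+$ in which $f_i=z_iy_i/y_i'$. Here $y_i$ is the coordinate defining $H_i$, or $1$ if the point is not on $H_i$, and similarly for $y_i'$. The lifts of the logarithmic coordinate fields commute with each other and with the fields $z_i\partial/\partial z_i$. So the connection on $E|_{D_I}$ is integrable, and it preserves $G=E_{I,\alpha}$. The lifts of $y_i\partial/\partial y_i$ and $y_i'\partial/\partial y_i'$ are
\[
y_i\frac{\partial}{\partial y_i}-z_i\frac{\partial}{\partial z_i}\qquad\text{and}\qquad y_i'\frac{\partial}{\partial y_i'}+z_i\frac{\partial}{\partial z_i}.
\]
Hence $G$ has the single exponent $-\alpha_i$ along $H_i$ and the single exponent $\alpha_i$ along $H_i'$. Its residue along $D_j$ is $R_j$.

By the projection formula, a divisor $H$ along which there is a single exponent $\epsilon$ contributes the factor $e^{\varphi(\epsilon)H}$ to the weighted Chern character. Since $H_i'-H_i$ is linearly equivalent to $D_i$, we obtain $\ch^\varphi(G)=c_{I,\alpha}$. Now apply Corollary \ref{cor:vanishing} on each component of $D_I$.
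\end{proof}

Combining these classes over all strata gives the residue formula.

\begin{thm}\label{thm:main}
Let $X$ be a smooth complex projective variety, $D$ a simple normal crossing divisor, and $E$ a vector bundle with an integrable connection having logarithmic poles along $D$. Let $A$ be a commutative $\Q$-algebra, and let $\varphi:\C\to A$ be $\Q$-linear with $\varphi(1)=1$. Then for every $p\geq 2$ we have $\ch_p^\varphi(E)=0$ and
\begin{multline*}
(-1)^{p-1}\ch_p(E)=\sum_{|\mu|=p-1}\sum_\alpha\frac{\varphi(\alpha)^\mu}{\mu!}\,c_1(E_{\mu,\alpha})\cdot D^\mu\\
+(p-1)\sum_{|\mu|=p}\sum_\alpha\frac{\varphi(\alpha)^\mu}{\mu!}\,\rk(E_{\mu,\alpha})\cdot D^\mu
\end{multline*}
in $H^{2p}_{\mathcal D}(X,\Q(p))\otimes_\Q A$.
\end{thm}

\begin{proof}
The first statement is Corollary \ref{cor:vanishing}. For the second, let $u$ be a variable, and write $c_{\mu,\alpha}=c_{I,\alpha}$ when $\mu$ has support $I$. Expanding the exponentials in \eqref{eq:stratum} gives
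\[
c_{\mu,\alpha}\cdot D^\mu=\sum_\nu\sum_{\alpha'}\frac{\varphi(\alpha')^\nu}{\nu!}\,\ch(E_{\mu+\nu,\alpha'})\cdot D^{\mu+\nu},
\]
where $\alpha'$ runs over the extensions of $\alpha$ to the support of $\mu+\nu$. Since $\sum_{\mu+\nu=\sigma}u^{|\mu|}/(\mu!\,\nu!)=(1+u)^{|\sigma|}/\sigma!$, it follows that
\[
\ch^{(1+u)\varphi}(E)=\sum_\mu u^{|\mu|}\sum_\alpha\frac{\varphi(\alpha)^\mu}{\mu!}\,c_{\mu,\alpha}\cdot D^\mu.
\]
By Lemma \ref{lem:strata}, only the terms with $|\mu|\geq p-1$ contribute to $\HH^p(X)\otimes A[u]$. So the polynomial
\[
\ch_p^{\tau\varphi}(E)=\sum_{d=0}^pT_d\,\tau^d,\qquad T_d=\sum_{|\mu|=d}\sum_\alpha\frac{\varphi(\alpha)^\mu}{\mu!}\,\ch_{p-d}(E_{\mu,\alpha})\cdot D^\mu,
\]
is divisible by $(\tau-1)^{p-1}$. Write it as $(\tau-1)^{p-1}(T_p\,\tau+c)$. The coefficient of $\tau^{p-1}$ gives $c=T_{p-1}+(p-1)T_p$, and the constant term gives $\ch_p(E)=T_0=(-1)^{p-1}c$. This is the stated formula.
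\end{proof}

\end{document}
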